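\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\e}{\varepsilon}
\newcommand{\K}{{\mathcal K}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Shock formation and the exact lifespan]
{Shock formation for hyperbolic systems and the exact lifespan of
multiple speed and elastic waves in three space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

This paper is about the breakdown of small solutions of quasilinear
systems with more than one wave speed. We show that shock formation is
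stable, in all dimensions and without symmetry of the data, for every
symmetric hyperbolic system with a simple genuinely nonlinear mode.
We then compute the limit of $\e\log T_\e$, where $T_\e$ is the
lifespan for data of size $\e$ in three space dimensions. We do this
for multiple speed wave equations, outside a star-shaped obstacle or in
Minkowski space, and for nonlinear elasticity.

The almost global bound $\log T_\e\ge c/\e$ is due to John and
Klainerman \cite{JK} for wave equations, to John \cite{J5} for elastic
waves (see also \cite{KS}), and to Keel, Smith and Sogge \cite{KSS} for
multiple speed systems outside star-shaped obstacles. For a scalar
equation in Minkowski space, John \cite{J4} and H\"ormander \cite{H}
found an explicit lower bound for $\liminf\e\log T_\e$. It was shown
to be sharp by John \cite{J3} for radial solutions, by Alinhac
\cite{A2} under a nondegeneracy condition on the data, and by Speck
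\cite{Sp1}, building on Christodoulou \cite{C}, without that condition.
Outside obstacles, see Godin \cite{G} for radial solutions and Katayama
and Kubo \cite{KK} for explicit lower bounds in the semilinear case.

In one space dimension the formation of shocks for general systems goes
back to Lax \cite{L} and John \cite{J1}. In higher dimensions the
proofs just mentioned, and those for the Euler equations in
\cite{LS,BSV}, use the fact that there is only one sound cone. Speck
\cite{Sp2,Sp3} has treated certain multiple speed systems of special
structure, in which the singularity forms in the fastest wave or in a
transported scalar. For elasticity, blowup has been obtained from
spherically symmetric or plane solutions \cite{J2,J1,ACY}. To our
knowledge, neither stable shock formation for general systems nor the
exact lifespan of elastic waves without symmetry was known.

Our approach differs from these in that we construct neither an eikonal
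function nor a self-similar profile. We instead estimate the graph of
the solution, which stays smooth while it becomes vertical, by using
coordinates tilted in the direction of one component of the solution.
The only quadratic form needed at top order is the symmetrizer of the
system, applied to Alinhac's good unknown \cite{A1}.

As in \cite{C}, the highest energies are allowed to blow up. We arrange
that a time derivative costs about $(T-t)^{-6/5}$ and a space
derivative only $(T-t)^{-4/5}$. Since the latter is integrable, below
top order we can afford a multiplier that loses one space derivative.
It records that the other families of waves cross the front quickly,
and it makes the rate of blowup of the lower energies independent of
their order. Repeated integration in time then shows that these
derivatives are bounded.

Let us now state the problems precisely. Let $\K\subset\R^3$ be either
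empty or a smooth compact obstacle which is strictly star-shaped with
respect to the origin. We consider
\begin{equation}\label{1.1}
\begin{cases}
(\partial_t^2-c_I^2\Delta)u^I=Q^I(u',u''),\quad 1\le I\le N,
 \quad (t,x)\in\R_+\times\R^3\backslash\K,\\
u|_{\partial\K}=0,\\
u(0,\cdot)=\e f,\quad \partial_tu(0,\cdot)=\e g,
\end{cases}
\end{equation}
where $f,g\in C_0^\infty(\R^3\backslash\K)$ and the speeds $c_I>0$ are
distinct. Here $u'$ is the space-time gradient, $\partial_0=\partial_t$,
and
$$
Q^I=B^I(u')+\sum B^{IJ,jk}_{K,l}\,\partial_lu^K\partial_j\partial_ku^J,
\qquad B^{IJ,jk}_{K,l}=B^{JI,jk}_{K,l}=B^{IJ,kj}_{K,l},
$$
with constant coefficients and quadratic forms $B^I$. Let $T_\e$ be the
supremum of the times up to which a $C^\infty$ solution exists.

Let $u_0$ solve the linear problem with data $(f,g)$. With $x=r\omega$,
$r=|x|$, its radiation fields are
$$
F^I(q,\omega)=\lim_{t\to\infty}
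\partial_r(ru_0^I)\bigl(t,(c_It+q)\omega\bigr).
$$
Let $e_I$ be the $I$-th basis vector and put $\hat\omega=(-c_I,\omega)$,
$$
a_I(\omega)=\frac1{2c_I^2}\sum B^{II,jk}_{I,l}
\hat\omega_j\hat\omega_k\hat\omega_l,\qquad
b_I(\omega)=\frac1{2c_I^2}B^I(\hat\omega\otimes e_I),
$$
\begin{equation}\label{1.2}
H=\sup_{I,q,\omega}\bigl(-a_I\partial_qF^I-b_IF^I\bigr),\qquad
H_0=\sup_{I,q,\omega}\bigl(-b_IF^I\bigr).
\end{equation}
Since $F^I\to0$ as $|q|\to\infty$, we have $H\ge H_0\ge0$.

\begin{theorem}\label{T1}
We always have $\liminf_{\e\to0}\e\log T_\e\ge 1/H$. If $H>H_0$, then
\begin{equation}\label{1.3}
\lim_{\e\to0}\e\log T_\e=1/H .
\end{equation}
In particular, if the $b_I$ vanish, as they do when there are no
semilinear terms, then \eqref{1.3} holds for all $f,g$, with
$1/0=\infty$.
\end{theorem}

The wave that breaks need not be the fastest one, and the supremum $H$
may be attained in an arbitrarily degenerate way. We claim only the
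lower bound when $H=H_0>0$, which is the case where the semilinear terms
make the limiting profile itself unbounded.

We turn to elastic waves in $\R^3$. Let $\mathcal W$ be a smooth stored
energy, defined for small $3\times3$ matrices $G$, with
$\mathcal W(RGR^T)=\mathcal W(G)$ for $R\in SO(3)$. The displacement
satisfies
\begin{equation}\label{1.4}
\partial_t^2u=\dv\mathcal W'(\nabla u)
=c_2^2\Delta u+(c_1^2-c_2^2)\nabla\dv u+Q(u',u''),
\end{equation}
where $Q$ vanishes to second order and we assume $c_1>c_2>0$. With
$u_0$ again the linear solution, set
$$
a=\frac1{2c_1^2}\frac{d^3}{dz^3}\mathcal W(z\,e_1\otimes e_1)\Big|_{z=0},
\qquad
F(q,\omega)=\lim_{t\to\infty}(r\dv u_0)\bigl(t,(c_1t+q)\omega\bigr).
$$

\begin{theorem}\label{T2}
For all $f,g\in C_0^\infty(\R^3)$, the solution of \eqref{1.4} with data
$(\e f,\e g)$ satisfies \eqref{1.3}, where $H=\sup(-a\,\partial_qF)$.
\end{theorem}

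Thus if $a\ne0$, and $\dv f$ and $\dv g$ do not both vanish identically,
the solution breaks down for every small $\e$.

Finally, consider an arbitrary symmetric hyperbolic system
\begin{equation}\label{1.5}
A_0(w)\partial_tw+\sum_{j=1}^nA_j(w)\partial_jw=0,\qquad
x\in\R\times\mathbb T^{n-1},
\end{equation}
where the $A_j$ are smooth and symmetric near $w=0$, and $A_0>0$.
Suppose that $\lambda(w)$ is a simple eigenvalue of $A_0^{-1}A_1$ which
is genuinely nonlinear at $0$. The integral curve $\gamma$ of its
eigenvector through $\gamma(0)=0$ can then be parametrized so that
$\lambda(\gamma(z))=\lambda(0)+z$. If $0\ne\sigma\in C_0^\infty(\R)$,
the data $\gamma(h\sigma(x_1/h))$ generate a plane wave which breaks at
time $T_*=1/\max(-\sigma')$.

\begin{theorem}\label{T3}
Given $\sigma$ and $k\ge4$, there are $m_0$ and $h_0>0$ with the
following property. Let $0<h<h_0$, and let
$w(0,x)=\gamma(h\sigma(x_1/h))+\varphi(x)$, where
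$\varphi\in C_0^\infty(\R\times\mathbb T^{n-1})$ is small in $H^{m_0}$,
depending on $h$. Then the lifespan $T$ of the solution of \eqref{1.5}
is finite, and $T\to T_*$ as $\|\varphi\|_{H^{m_0}}\to0$. The solution
stays bounded, $\|\nabla w(t,\cdot)\|_\infty$ is comparable to
$(T-t)^{-1}$, and the graph of $w$ extends to $t=T$ as a $C^{k-1}$
manifold.
\end{theorem}

Nothing is assumed about the other eigenvalues, about other directions
of propagation, or about the set where $\sigma'$ is least. The theorem
therefore applies to any simple genuinely nonlinear mode, fast or slow,
of anisotropic elasticity, magnetohydrodynamics or crystal optics,
written in symmetric form.

The main estimate is proved in \S2, and Theorem \ref{T3} is deduced from
it in \S3. In \S4 we give the energy and decay estimates needed outside
obstacles. These are used in \S5 to follow the solution of \eqref{1.1}
until just before it breaks. In \S6 we apply the main estimate from that
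time on, which finishes the proof of Theorem \ref{T1}. Elastic waves are
treated in \S7.

\section{$L^2$ estimates for the graph of a solution}

Let $\Sigma$ be a flat torus or $S^2$, and let $X_1,\dots,X_d$ be the
coordinate fields or the rotation fields, respectively. Put
$X_0=\partial_t$. For $(t,q,\omega)\in[0,T]\times\R\times\Sigma$ we
consider
\begin{equation}\label{2.1}
Pv\equiv\sum_{j=0}^dA_jX_jv+(h^{-1}J+A)\partial_qv=Bv .
\end{equation}
Here $v=(v^1,v^\perp)$ with $v^1$ scalar. The matrices $A$ and $B$ are
smooth functions of $(t,q,\omega,v)$, while
$$
A_j=A_j(t,q,\omega,hv),\qquad A_0(t,q,\omega,0)=I,\qquad
J=\diag\bigl(0,J^\perp(t,\omega)\bigr).
$$
All of them except $B$ are symmetric, and $J^\perp$ is invertible.

Fix a smooth function $\kappa(\omega)$. If $\kappa\,\partial_qv^1<1$, we
can use $y=q-\kappa v^1$ as a coordinate in place of $q$. We write
\begin{equation}\label{2.2}
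U(t,y,\omega)=v(t,q,\omega),\qquad \phi=\kappa U^1,\qquad
\mu=1+\phi_y=(1-\kappa\,\partial_qv^1)^{-1}.
\end{equation}
Thus $q=y+\phi$, $\partial_qv=U_y/\mu$, and $\mu>0$ while $v$ is smooth.
Let $Z$ denote any of $\partial_y,X_0,\dots,X_d$ in the coordinates
$(t,y,\omega)$. We let $Z^\alpha$ denote a product of $|\alpha|$ of
these fields, and set $U_\alpha=Z^\alpha U$.

Our hypotheses involve constants $K_0\ge1$ and $K$. For $|v|\le2K_0$ we
assume that
\begin{equation}\label{2.3}
|\kappa|+|\partial_vA|\le K_0,\qquad
\|(A_j,A,B,J,(J^\perp)^{-1},\kappa)\|_{C^{m+2}}\le K .
\end{equation}
At $t=0$ we assume that $\kappa\,\partial_qv^1<1$ and
\begin{equation}\label{2.4}
\begin{gathered}
|U|+|U_y|\le K_0,\qquad \sum_{|\alpha|\le m}\|U_\alpha\|_2\le K,\\
\mu_t\le-1/K_0\quad\text{wherever }\ \mu\le1/K_0 .
\end{gathered}
\end{equation}

\begin{theorem}\label{main}
Given $K_0$ and $k\ge4$, there are $m$ and $\Lambda$ such that the
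following holds whenever $K\ge\Lambda$ and $0<h,T\le K^{-\Lambda}$. Let
$v$ be a smooth compactly supported solution of \eqref{2.1} on $[0,T]$,
and assume \eqref{2.3} and \eqref{2.4}. Then $\kappa\,\partial_qv^1<1$
on $[0,T]$, and
\begin{equation}\label{2.5}
|U_\alpha|\le K^2\quad\text{for }|\alpha|\le k .
\end{equation}
Moreover $\mu\ge(T-t)/2K_0$.
\end{theorem}

In the proof, $C_0$ denotes constants depending only on $K_0$, $\Sigma$
and the size of the system. Constants $C$ may also depend on $m$, and
$K_*$ denotes any quantity of the form $CK^C$. We choose $\Lambda$ last,
so that each of the finitely many quantities $K_*h$ and
$K_*T^{1/(3m)}$ that occur is as small as we wish. Integrals are with
respect to $dy\,d\omega$, and $\rho=T-t$.

By continuity in $T$, it is enough to assume \eqref{2.5} and to improve
$K^2$ to $CK$. The condition $\kappa\,\partial_qv^1<1$ persists because
$\mu$ is bounded above. From \eqref{2.4} and \eqref{2.5} we get
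$|U|+|U_y|\le\frac32K_0$ and
\begin{equation}\label{2.6}
\begin{gathered}
\rho/2K_0\le\mu\le C_0,\qquad -\mu_t\le(\rho^{-1}+K_*)\mu,\\
|Z\mu|\le K_*\rho^{-1/2}\mu\quad\text{if }Z\ne\partial_t .
\end{gathered}
\end{equation}
Indeed, for fixed $(y,\omega)$ either $\mu\ge1/2K_0$ on $[0,T]$ or
$\mu_t\le-1/2K_0$ on $[0,T]$. As $\mu(T)>0$, this gives the first bound.
The second follows from $0<\mu(T)\le\mu+\rho\mu_t+K_*\rho^2$. For the
third, $\mu>0$ and $|Z^2\mu|\le K_*$ along the complete integral curves
of $Z$, whence $|Z\mu|\le K_*\mu^{1/2}$.

In the new coordinates
$$
\mu P=\mu\sum A_jX_j+\cA\partial_y,\qquad
\cA=h^{-1}J+A-\sum(X_j\phi)A_j,
$$
and the equation becomes
\begin{equation}\label{2.7}
\mathcal F\equiv\mu\Bigl(\sum A_jX_jU-BU\Bigr)+\cA U_y=0 .
\end{equation}
We regard $\mathcal F$ as a function of $(t,y,\omega)$, $U$ and the
$ZU$. If $S=\diag(1,(J^\perp)^{-1})$, then
\begin{equation}\label{2.8}
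S\mathcal F=h^{-1}(0,U_y^\perp)+\mathcal G .
\end{equation}
Here $\mathcal G$ vanishes when $U$ and the $ZU$ do. It is a polynomial
in the $ZU$ whose only nonlinear terms are products of components of
$U_y$ and $X_jU$, and its coefficients have derivatives bounded by
$K_*$. In particular $|U_y^\perp|\le K_*h$.

The good unknowns and their energies are
$$
W_\alpha=U_\alpha-\kappa U^1_\alpha\,U_y/\mu,\qquad
\cE_\alpha=\int\mu\,\langle A_0W_\alpha,W_\alpha\rangle .
$$
Since $\mu=1+\kappa U^1_y$, we have
\begin{equation}\label{2.9}
U^1_\alpha=\mu W^1_\alpha,\qquad
U^\perp_\alpha=W_\alpha^\perp+\kappa W^1_\alpha U_y^\perp
=W^\perp_\alpha+O(K_*h|W_\alpha|).
\end{equation}
If $Z^\alpha$ contains $\alpha_0$ factors $\partial_t$, we set
$$
[\alpha]=\tfrac65\alpha_0+\tfrac45(|\alpha|-\alpha_0),\qquad
p(\alpha)=\max\bigl(p_0,[\alpha]-\tfrac m{10}\bigr)+\tfrac{[\alpha]}m .
$$
The integer $p_0\ge2$ will be a constant of type $C_0$. We take
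$m=100(p_0+\nu+k+3)$, where $\nu>(1+\dim\Sigma)/2$ is an integer. As a
function of $[\alpha]$, $p$ has slope between $1/m$ and $1+1/m$.

We shall show that
\begin{equation}\label{2.10}
\cE_\alpha(t)\le\rho^{-2p(\alpha)},\qquad|\alpha|\le m,\quad0\le t<T .
\end{equation}
This is true at $t=0$ with room to spare, since
$\cE_\alpha(0)\le K_*/T$. By a second continuity argument we may assume
\eqref{2.10} on an interval $[0,t']$, $t'<T$, provided we improve it
there by a factor $1/2$. The next three lemmas are proved under this
assumption. We write
$$
e_\alpha=\rho^{-1-2p(\alpha)+1/(3m)} .
$$

\begin{lemma}\label{low}
If $[\beta]\le m/12$, then $\|U_\beta\|_2+\|U_\beta\|_\infty\le CK$.
Furthermore, let $|\alpha|\le m$ and let $R$ be a product of components
of $U_{\beta_1},\dots,U_{\beta_l}$, $1\le l\le m+3$, with
\begin{equation}\label{2.11}
|\beta_i|<|\alpha|,\qquad[\beta_i]\le[\alpha]-\tfrac25,\qquad
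\sum[\beta_i]\le[\alpha]+2 .
\end{equation}
Then $\int|W_\alpha||R|\le K_*e_\alpha$.
\end{lemma}

\begin{proof}
By \eqref{2.6}, \eqref{2.9} and \eqref{2.10},
\begin{equation}\label{2.12}
\|U_\beta\|_2+\|W_\beta\|_2\le C_0\rho^{-p(\beta)-1/2}.
\end{equation}
Hence $\|U_\beta\|_\infty\le C\rho^{-p(\beta)-\nu-1}$ for
$|\beta|\le m-\nu$, by the Sobolev lemma. Let $[\beta]\le m/12$ and
$n=p_0+\nu+3$. Then $[\beta]+\frac65n\le m/10$, so
$\partial_t^nU_\beta$ is $O(\rho^{1-n})$ in $L^2\cap L^\infty$. The
first assertion follows from Taylor's formula at $t=0$, because
$$
\int_0^t(t-s)^{n-1}(T-s)^{1-n}\,ds\le T .
$$

Call a factor of $R$ high if $[\beta_i]>m/12$. If at most one factor is
high, we apply \eqref{2.12} to the factor with the largest $[\beta_i]$
and use $p(\beta_i)\le p(\alpha)-2/(5m)$.

Suppose that two or more factors are high. For each of them
$p(\beta_i)+\nu+1\le[\beta_i]-m/15$. All but the largest have
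$[\beta_i]\le\frac35m+1$, so that $|\beta_i|\le m-\nu$, and we take
these in $L^\infty$. This gives
$\|R\|_2\le K_*\rho^{-[\alpha]-2+2m/15}\le K_*\rho^{1-p(\alpha)}$,
which suffices.
\end{proof}

We call a sum of such products, with coefficients $O(K_*)$, a remainder.

\begin{lemma}\label{comm}
If $3\le|\alpha|\le m$, then
$\mu PW_\alpha=-\alpha_0\mu_tA_0U_\alpha+R_\alpha$, where
\begin{equation}\label{2.13}
\int|W_\alpha||R_\alpha|\le C_0\rho^{-1}\cE_\alpha+K_*e_\alpha .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal F_Z$ be the derivative of $\mathcal F$ with respect to the
argument $ZU$. For any vector $\xi$ we find, using \eqref{2.7} in the
second formula,
\begin{equation}\label{2.14}
\mathcal F_{X_j}\xi=A_j(\mu\xi-\kappa\xi^1U_y),\qquad
\mathcal F_{\partial_y}\xi=\cA(\xi-\kappa\xi^1U_y/\mu).
\end{equation}
In particular $\mathcal F_{X_j}U_\beta=\mu A_jW_\beta$. Expanding
$S^{-1}Z^\alpha(S\mathcal F)=0$ gives
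\begin{multline}\label{2.15}
0=\sum_Z\mathcal F_ZZU_\alpha+\mathcal F_UU_\alpha
+\sum_j\mathcal F_{X_j}[Z^\alpha,X_j]U\\
+\sum_{Z',Z}S^{-1}\bigl(Z'(S\mathcal F_Z)\bigr)U_{\alpha'}+R .
\end{multline}
In the last sum $Z'$ runs over the factors of $Z^\alpha$, and
$Z^{\alpha'}=Z^{\alpha''}Z$, where $Z^{\alpha''}$ is $Z^\alpha$ with
that factor deleted. Each factor in $R$ arises from $Z^\alpha$ either by
deleting at least one field, or by deleting at least two and appending
one. By \eqref{2.8}, $R$ contains no negative power of $h$. It is
therefore a remainder.

By \eqref{2.14}, the first term in \eqref{2.15} equals
$\mu PW_\alpha+\mu^2W^1_\alpha P(\kappa\,\partial_qv)$. In the original
coordinates $|\partial_qv|\le C_0/\mu$ and $|X_jv|\le K_*/\mu$, and the
$v$-derivatives of the $A_j$ are $O(Kh)$. Differentiating \eqref{2.1} in
$q$ therefore shows that
$$
\mu^2|P(\kappa\,\partial_qv)|\le C_0+K_*\mu .
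$$
Likewise $|\mathcal F_UU_\alpha|\le(C_0+K_*\mu)|W_\alpha|$, since apart
from $(\partial_vA\cdot U_\alpha)U_y$ every term contains one of the
factors $h$, $\mu$ or $U^1_\alpha=\mu W^1_\alpha$. The third term in
\eqref{2.15} is a combination of terms $\mu A_jW_\beta$ with
$|\beta|=|\alpha|$ and $[\beta]=[\alpha]$. All of these errors satisfy
\eqref{2.13}.

In the last sum $|\alpha'|=|\alpha|$ and
$[\alpha']\le[\alpha]+\frac25$, so that
\begin{equation}\label{2.16}
\rho^{-1/2}\int\mu|W_\alpha||W_{\alpha'}|\le Ce_\alpha .
\end{equation}
If $Z=X_j$, then by \eqref{2.14} and \eqref{2.9} the summand is
$$
(Z'\mu)A_jU_{\alpha'}+O(K_*\mu|W_{\alpha'}|).
$$
The second term is covered by \eqref{2.16}. For the first there are
three cases.
\begin{itemize}
\item If $Z'\ne\partial_t$, we use the last bound in \eqref{2.6} and
\eqref{2.16}.
\item If $Z'=\partial_t$ and $j\ge1$, then
$[\alpha']=[\alpha]-\frac25$ and we use \eqref{2.12}.
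\item If $Z'=\partial_t$ and $j=0$, we get $\mu_tA_0U_\alpha$. This
happens $\alpha_0$ times.
\end{itemize}

If $Z=\partial_y$, the summand is $O(K_*|U_{\alpha'}|)$, because the
singular term in \eqref{2.8} has constant coefficients. Now
$U^1_{\alpha'}=\mu W^1_{\alpha'}$, while
$U^\perp_{\alpha'}=-hZ^{\alpha''}\mathcal G^\perp$. We expand the latter
and use \eqref{2.14}. After absorbing a term $K_*h|U_{\alpha'}|$ we get
$$
|U_{\alpha'}|\le K_*\mu\sum_\beta|W_\beta|+|R|,
$$
where $Z^\beta$ runs over the products of $Z^{\alpha''}$ with one more
field, and $R$ is a remainder. Thus \eqref{2.16} and Lemma \ref{low}
apply.
\end{proof}

We now take the usual energy identity for $P$ in the variables
$(q,\omega)$, and recall that $dq=\mu\,dy$. The divergence of the
coefficients of $P$ is bounded by $C_0/\mu+K_*$. Also, by \eqref{2.9},
$$
\langle W_\alpha,A_0U_\alpha\rangle
=|W_\alpha^\perp|^2+O\bigl((\mu+K_*h)|W_\alpha|^2\bigr).
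$$
Lemma \ref{comm} therefore yields
\begin{equation}\label{2.17}
\tfrac12\cE_\alpha'\le-\alpha_0\int\mu_t|W^\perp_\alpha|^2
+C_0\rho^{-1}\cE_\alpha+K_*e_\alpha .
\end{equation}
Below top order the first term on the right can be removed by means of
the following

\begin{lemma}\label{flux}
If $3\le|\alpha|<m$, there is a function $\mathcal I_\alpha(t)$ with
$|\mathcal I_\alpha|\le K_*h\,\cE_\alpha$ and
$$
\mathcal I_\alpha'+\int|W^\perp_\alpha|^2
\le K_*h\rho^{-1}\cE_\alpha+K_*e_\alpha .
$$
\end{lemma}

\begin{proof}
The symmetric matrix $\mathcal C=hA_0^{-1/2}\cA A_0^{-1/2}$ equals
$J+O(K_*h)$ in $C^1$. Let $\vartheta(z)=0$ for $|z|<1/2K$ and
$\vartheta(z)=1/z$ otherwise, and put
$\cM=hA_0^{1/2}\vartheta(\mathcal C)A_0^{-1/2}$. Then $\cM A_0$ and
$\cM\cA$ are symmetric. Since the nonzero eigenvalues of $J$ have
modulus at least $1/K$, we have, in $C^1$,
$$
\cM=O(K_*h),\qquad \cM\cA=\diag(0,I)+O(K_*h).
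$$
Write $W=W_\alpha$ and
$\mathcal I_\alpha=\int\phi\mu\langle\cM A_0W,W\rangle$. Integration by
parts gives
\begin{multline*}
\mathcal I_\alpha'-\int\langle\partial_y(\phi\cM\cA)W,W\rangle
=\int\langle\partial_t(\phi\mu\cM A_0)W,W\rangle\\
+2\int\phi\Bigl\langle W,\cM\Bigl(\mu PW-\mu\sum_{j\ge1}A_jX_jW\Bigr)
\Bigr\rangle .
\end{multline*}
On the left, $-\partial_y(\phi\cM\cA)=(1-\mu)\diag(0,I)+O(K_*h)$. On the
right we use Lemma \ref{comm} for $\mu PW$. Finally, if
$Z^\beta=X_jZ^\alpha$ with $j\ge1$, then
$\mu X_jW=\mu W_\beta+O(K_*|W|)$, and
$\int\mu|W||W_\beta|\le Ce_\alpha$ because
$p(\beta)\le p(\alpha)+\frac45(1+\frac1m)$.
\end{proof}

\noindent{\bf End of proof of Theorem \ref{main}:}
If $3\le|\alpha|<m$, we set
$\tilde\cE_\alpha=\cE_\alpha+2m(\sup|\mu_t|)\,\mathcal I_\alpha$, the
supremum being over all $(t,y,\omega)$. Then \eqref{2.17} and Lemma
\ref{flux} give
$$
\tfrac12\tilde\cE_\alpha'\le C_0\rho^{-1}\tilde\cE_\alpha+K_*e_\alpha .
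$$
If $|\alpha|=m$, we set $\tilde\cE_\alpha=\cE_\alpha$. The second bound
in \eqref{2.6} gives the same inequality with $C_0+\alpha_0$ in place of
$C_0$, and in this case
$p(\alpha)\ge\alpha_0+m/10\ge\alpha_0+p_0$.

Since $C_0$ does not depend on $m$, we may choose $p_0\ge C_0+1$. In
both cases, with $p=p(\alpha)$, we then have
$(\rho^{2p-2}\tilde\cE_\alpha)'\le K_*T^{1/(3m)}\rho^{-3}$. Hence
$$
\rho^{2p}\tilde\cE_\alpha(t)\le K_*T^{2p-1}+K_*T^{1/(3m)}\le\tfrac14 .
$$
If $|\alpha|\le2$, Lemma \ref{low} gives $\cE_\alpha\le K_*\rho^{-1}$
directly. We have improved \eqref{2.10}, which therefore holds on
$[0,T)$. The first part of Lemma \ref{low} now improves \eqref{2.5}.
\qed

\section{Shock formation for symmetric hyperbolic systems}

\begin{corr}\label{blow}
Let $m,\Lambda,K,h$ be as in Theorem \ref{main}, and assume \eqref{2.3}
for $0\le t\le K^{-\Lambda}$. Let $v$ be the maximal solution of
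\eqref{2.1} with $C_0^\infty$ data satisfying \eqref{2.4}, and suppose
that $\mu_0=\inf\mu(0,\cdot)<K^{-\Lambda}/2K_0$. Then its lifespan $T$
is at most $2K_0\mu_0$, and \eqref{2.5} holds on $[0,T)$. Also
$\inf\mu(t,\cdot)$ is comparable to $T-t$, and $\mu$ vanishes at a point
$(T,y,\omega)$ with $\mu(0,y,\omega)\le1/K_0$.
\end{corr}

\begin{proof}
Theorem \ref{main} applies on $[0,T']$ whenever
$T'<\min(T,K^{-\Lambda})$. It gives $T'\le2K_0\mu_0$, so that
$T\le2K_0\mu_0$, and it gives \eqref{2.5} and $\mu\ge(T-t)/2K_0$. Thus
$\mu$ extends to $t=T$ as a Lipschitz function, equal to one outside a
compact set. If it had no zero, $v$ would be bounded in $C^1$, and the
standard continuation criterion would extend it beyond $T$. The
remaining assertions follow from $|\mu_t|\le K_*$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T3}:}
After a linear change of $w$ we may assume that $A_0(0)=I$ and
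$A_1(0)-\lambda(0)I=\diag(0,J^\perp)$. Then $\gamma'(0)=(\beta,0)$ with
$\beta\ne0$. Put
$$
q=(x_1-\lambda(0)t)/h,\qquad\omega=(x_2,\dots,x_n),\qquad w=hv .
$$
The system takes the form \eqref{2.1}, with bounds uniform in $h$. The
graph of the plane wave is parametrized by
$$
q=\xi+t\sigma(\xi),\qquad v=h^{-1}\gamma(h\sigma(\xi)).
$$
Take $\kappa=T_*/\beta$. Then $y=\xi-(T_*-t)\sigma(\xi)+O(h)$, with all
derivatives. Hence $U$ is smooth in $(t,y,h)$ for $t$ near $T_*$ and $h$
near $0$, and $\mu=(1+t\sigma')/\partial_\xi y$.

At a zero of $\mu(T_*,\cdot)\ge0$ we have $\partial_\xi\mu=0$, and so
$\mu_t=\sigma'/\partial_\xi y<0$. By compactness there is a $K_0$, and
then a $K$, so that \eqref{2.3} and \eqref{2.4} hold with room to spare
at each time $T_*-\theta$, for all small $\theta,h>0$. At that time
$\inf\mu\le C\theta$.

Fix $h\le K^{-\Lambda}$ and a small $\theta$. The plane wave is smooth
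on $[0,T_*-\theta]$. If $\varphi$ is small in $H^{m+\nu+1}$, then by
continuous dependence on the data the perturbed solution exists there
too. It satisfies the hypotheses of Corollary \ref{blow} at time
$T_*-\theta$. Thus $|T-T_*|\le C\theta$. The other assertions follow
from the corollary and \eqref{2.2}. \qed

\section{$L^2$ and pointwise estimates outside of star-shaped obstacles}

We return to \eqref{1.1}. By scaling we may assume that
$\K\subset\{|x|<1\}$. Let $\Gamma$ denote any of the translations, the
rotations $\Omega_{ij}$, or $L=t\partial_t+r\partial_r$. Set
$$
\|v\|_{(t)}=\sup_{s\le t}\|v'(s,\cdot)\|_2+\sup_{R\ge1}R^{-1/2}
\bigl\|\,|v'|+R^{-1}|v|\,\bigr\|_{L^2([0,t]\times\{|x|<R\})},
$$
and $E_l(t)=\sum_{|\alpha|\le l}\|\Gamma^\alpha u\|_{(t)}$, $E_{-1}=0$.
We write $\square_c$ for the linear operator in \eqref{1.1}, and
$(\square_\gamma v)^I=(\square_cv)^I+
\sum\gamma^{IJ,jk}\partial_j\partial_kv^J$. We shall use two known
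linear estimates.

\begin{proposition}
Let $v$ be smooth and vanish on $\partial\K$ and for large $|x|$. If
$\gamma^{IJ,jk}=\gamma^{JI,jk}=\gamma^{IJ,kj}$ is uniformly small, then
\begin{multline}\label{4.1}
\|v\|_{(t)}^2\le C\|v'(0,\cdot)\|_2^2\\
+C\int_0^t\!\!\int\Bigl(|v'|+\frac{|v|}{\langle x\rangle}\Bigr)
\Bigl(|\square_\gamma v|+
\Bigl(|\gamma'|+\frac{|\gamma|}{\langle x\rangle}\Bigr)|v'|\Bigr)dx\,ds .
\end{multline}
If $v=0$ for $t\le0$, then
\begin{equation}\label{4.2}
(1+t)|\Gamma^\alpha v|\le C\sum_{|\beta|\le|\alpha|+7}\int_0^t
\Bigl(\int|\Gamma^\beta\square_cv|\frac{dx}{|x|}
+\|\Gamma^\beta\square_cv\|_{L^2(|x|<4)}\Bigr)ds .
\end{equation}
\end{proposition}

The first is the local energy estimate of Metcalfe and Sogge
\cite{MS2,MS3}, which comes from the multipliers $\partial_t$ and
$(r\partial_r+1)/(r+R)$. The second is Theorem 3.1 of \cite{MS1}, which
extends Theorem 4.1 of \cite{KSS} to several factors $L$. For
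$\K=\emptyset$ it is Proposition 2.1 of \cite{KSS}.

Fix a large integer $M$.

\begin{lemma}\label{energy}
Suppose that for $|\beta|\le M/2+1$ we have
$$
|\Gamma^\beta u'|\le\delta,\qquad
|\Gamma^\beta u'|\le\theta_2(t)+\delta\langle x\rangle^{-3/2},
$$
and that for $|\beta|\le1$ this holds with $\theta_1(t)$ in place of
$\theta_2(t)$. If $\delta$ is small, then
\begin{equation}\label{4.3}
E_l(t)\le C\e+C\int_0^t(\theta_1E_l+\theta_2E_{l-1})\,ds,\qquad l\le M .
\end{equation}
\end{lemma}

\begin{proof}
We use modified vector fields, as in \cite{MS1,MS3}. Let $\chi_0$ vanish
for $|x|\le1$ and equal one for $|x|\ge2$. Let $\tilde\Gamma$ denote any
of $\partial_t$, $\chi_0\partial_j$, $\chi_0\Omega_{ij}$ or
$\tilde L=t\partial_t+\chi_0r\partial_r$. These preserve the boundary
condition. Up to a multiple of $\square_c$, their commutators with
$\square_c$ are second order operators with time independent
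coefficients supported in $|x|\le2$.

Apply \eqref{4.1} to $v=\tilde\Gamma^\alpha u$, $|\alpha|\le l$, with
$\gamma$ given by the quasilinear terms. The nonlinear terms in
$\square_\gamma v$ are bounded by products
$|\Gamma^\beta u'||\Gamma^{\beta'}u'|$ with $|\beta|,|\beta'|\le l$ and
$|\beta|+|\beta'|\le l+1$. By our hypotheses and Hardy's inequality,
they contribute at most $CY$, where
$$
Y=\e^2+\delta E_l(t)^2+E_l(t)\int_0^t(\theta_1E_l+\theta_2E_{l-1})\,ds .
$$
The same is true of the data and of the terms with $\gamma$ and
$\gamma'$. The linear commutator terms contribute at most
$C\|v\|_{(t)}$ times their norm in $L^2([0,t]\times\{|x|<2\})$.

We show that $\|\Gamma^\alpha u\|^2_{(t)}\le CY$ for $|\alpha|\le l$ by
induction on the number $j$ of factors $L$. First let
$v=\partial_t^i\tilde L^ju$, $i+j\le l$. Its commutator terms involve
fewer than $j$ factors $L$, so $\|v\|^2_{(t)}\le CY$.

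Next apply local elliptic regularity for the Dirichlet problem to
$c_I^2\Delta v^I=\partial_t^2v^I-(\square_cv)^I$. The terms coming from
$Q$ are $O(\delta E_l)$ in the local norms. We get the required bounds on
$|x|<3$ for all $\partial^\beta\tilde L^ju$ with $|\beta|+j\le l+1$.
These control the commutator terms of every remaining
$\tilde\Gamma^\alpha$ with $j$ factors $\tilde L$. Since
$\tilde\Gamma=\Gamma$ for $|x|\ge2$, the induction is complete. Thus
$E_l^2\le CY$, which gives \eqref{4.3}.
\end{proof}

For the rest of this section we assume that
\begin{equation}\label{4.4}
E_M(t)\le C_1\e(1+t)^\eta,
\end{equation}
where $\eta>0$ is small depending on $M$. Constants may depend on $C_1$,
and $t^{\sigma+}$ stands for $t^{\sigma+C(M)\eta}$. Note that
$r\le C(1+t)$ on the support of $u$.

\begin{lemma}\label{decay}
For $t\ge1$ and $|\alpha|\le M-15$,
\begin{equation}\label{4.5}
|\Gamma^\alpha u|+|\Gamma^\alpha u'|\le C\e t^{-1+},\qquad
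|\Gamma^\alpha(u^I)'|\le
\frac{C\e\,t^{1+}}{\langle r\rangle^2\langle r-c_It\rangle}.
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{4.2} to $u$, cut off near $t=0$, and sum over dyadic values
of $|x|$. This gives $|\Gamma^\alpha u|\le C\e t^{-1+}$ for
$|\alpha|\le M-12$.

It remains to prove the second bound when $r\ge1$ and $|r-c_It|\ge1$.
Let $\psi=r\Gamma^\alpha u^I$ and
$$
\Phi=(\partial_t^2-c_I^2\partial_r^2)\psi
=r(\square_c\Gamma^\alpha u)^I+c_I^2r^{-2}\Delta_{S^2}\psi .
$$
As in \cite{KS}, we eliminate $\partial_t$ by means of $L$. The result is
\begin{equation}\label{4.6}
\partial_r\bigl((r^2-c_I^2t^2)\partial_r\psi\bigr)
=t^2\Phi+2r\partial_rL\psi-L(L-1)\psi .
\end{equation}
We have $|L^j\psi|\le C\e t^{0+}$ for $j\le2$. By \eqref{4.4} and the
Sobolev lemma on $S^2$,
$\int_r^\infty|\Phi|\,dr'\le C\e t^{0+}/r$. Integrating \eqref{4.6}
from $r$ to $\infty$, by parts in the middle term, we get
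$$
|r-c_It||\partial_r\psi|\le C\e t^{1+}/r .
$$
This bounds the radial derivative. The other derivatives are expressed
through it, $t^{-1}L$ and $r^{-1}\Omega$.
\end{proof}

We shall need more precise information near each light cone. Fix
$\delta_0>0$ small and $t_0$ large, so that the sets
$$
\mathcal Z_I=\{t\ge t_0,\ |r-c_It|\le3\delta_0t\}
$$
are disjoint and lie in $r\ge\max(5,c_It/2)$. On $\mathcal Z_I$ we use
the coordinates $s=\log t$, $q=r-c_It$ and $\omega$. Then
$\partial_q=\partial_r$ and
$\partial_s=t(\partial_t+c_I\partial_r)=L-q\partial_q$. Let $D$ denote
any of $\partial_s$, $\partial_q$, $q\partial_q$, $\Omega_{ij}$. We
write $\cO(t^\sigma)$ for a function whose $D$-derivatives of order at
most $M-20$ are $O(t^{\sigma+})$. Let $\chi\in C_0^\infty(-2,2)$ equal
one on $[-1,1]$, and define
$$
V^I=\e^{-1}\chi(q/\delta_0t)\,\partial_r(ru^I).
$$

\begin{lemma}\label{zone}
On $\mathcal Z_I$, both $\partial_r(ru^I)$ and $q\partial_r(ru^I)$ are
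$\e\cO(1)$, and
\begin{equation}\label{4.7}
ru'=\partial_r(ru^I)\,\hat\omega\otimes e_I+\e\,\cO(t^{-1}).
\end{equation}
Furthermore $V=V^I$ satisfies
\begin{equation}\label{4.8}
\partial_sV+\e a_IV\partial_qV+\e b_IV^2=R,
\end{equation}
where $R=\cO(t^{-1})$ is supported in $\mathcal Z_I$.
\end{lemma}

\begin{proof}
Put $\psi^J=ru^J$ and $\zeta^J=(r-c_Jt)\partial_r\psi^J$. By
\eqref{4.5}, their $\Gamma$-derivatives are $O(\e t^{0+})$ on
$\mathcal Z_I$. We have $q\partial_r\psi^J=q(r-c_Jt)^{-1}\zeta^J$, and
the coefficient is smooth and homogeneous of degree zero on
$\mathcal Z_I$. It follows that $q\,ru'$ is a combination of $\psi$,
$\Gamma\psi$ and $\zeta$ with coefficients of this kind.

Now multiply \eqref{4.6}, for $\psi^J$, by $q/(r+c_Jt)$. This expresses
$q\partial_r\zeta^J$ as a polynomial, without constant term, in
$\Gamma^\beta\psi$, $|\beta|\le2$, and $\Gamma^\beta\zeta$,
$|\beta|\le1$. Its coefficients have bounded $D$-derivatives. If we
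count $\zeta$ as a first derivative, each factor $q\partial_r$ can thus
be exchanged for fields $\Gamma$ without raising the order. By
induction, the $D$-derivatives of $\psi$ and $\zeta$ of order at most
$M-17$ are $O(\e t^{0+})$.

In particular $\partial_r\psi^J=\e\cO(t^{-1})$ for $J\ne I$. Since
$\partial_t\psi^J=-c_J\partial_r\psi^J+t^{-1}(L\psi^J-\zeta^J)$, we
obtain \eqref{4.7}. The equation for $u^I$ reads
$$
\partial_s(\partial_t-c_I\partial_r)\psi^I
=trQ^I+c_I^2tr^{-2}\Delta_{S^2}\psi^I .
$$
We insert \eqref{4.7} and its first derivatives, and use
$t/r=1/c_I-q/c_Ir$. This gives \eqref{4.8} for
$\e^{-1}\partial_r\psi^I$. The cutoff only produces errors where
$|q|\ge\delta_0t$, and there $\partial_r\psi^I=\e\cO(t^{-1})$.
\end{proof}

\section{Lower bounds for the lifespan}

We now improve \eqref{4.4}. By the local existence theory this shows
that the solution exists on the intervals considered. Let $\|\cdot\|_l$
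be the sum of the $L^2(dq\,d\omega)$ norms of the derivatives of order
at most $l$ with respect to $\partial_q$, $q\partial_q$ and $\Omega$.
Since $|q|\le Ct$ on the support of $R$, we have
$\|R\|_{M-20}\le Ce^{-s/3}$.

Let us first take $s\le s_1=\e^{-1/2}$. The energy inequality for
\eqref{4.8} gives
$$
\frac d{ds}\|V\|_{M-20}\le C\e\|V\|_{M-20}^2+Ce^{-s/3},
$$
and so $\|V\|_{M-20}\le C$. Derivatives in $s$ are then bounded by using
the equation.

Away from the sets $|r-c_It|\le\delta_0t$, $t\ge t_0$, \eqref{4.5} gives
$|\Gamma^\beta u'|\le C\e\langle x\rangle^{-3/2}$. On these sets we use
\eqref{4.7}. Thus Lemma \ref{energy} applies with $\delta=C\e$ and
$\theta_1=\theta_2=C\e/(1+t)$. It gives
$E_M\le C_2\e\exp(C\e^{1/2})$, with $C_2$ independent of $C_1$. If we
choose $C_1=4C_2$, this improves \eqref{4.4} for $s\le s_1$.

Set $F^I_\e=V^I(s_1,\cdot)$. By \eqref{4.8},
$$
\|F^I_\e-V^I(s,\cdot)\|_{C^4}\le C(\e^{1/2}+e^{-s/3}),\qquad s\le s_1 .
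$$
For fixed $s$, $V^I(s,\cdot)$ converges as $\e\to0$ to the corresponding
function for $u_0$. The same estimates with $Q=0$ show that the latter
converges in $\|\cdot\|_{M-20}$ as $s\to\infty$, and its limit is $F^I$
by definition. Consequently
\begin{equation}\label{5.1}
F^I_\e\to F^I\ \text{ in }C^4,\qquad H_\e\to H,
\end{equation}
where $H_\e$ is given by \eqref{1.2} with $F_\e$ in place of $F$.

For $s\ge s_1$ put $\tau=\e(s-s_1)$. Let $\tilde V$ solve \eqref{4.8}
with $R=0$ and $\tilde V=F_\e$ at $\tau=0$. Omitting the index $I$, we
have
\begin{equation}\label{5.2}
\begin{gathered}
\tilde V=\frac{F_\e(\xi,\omega)}{1+\tau bF_\e},\qquad
q=\xi+\int_0^\tau\frac{aF_\e\,d\tau'}{1+\tau'bF_\e},\\
\partial_\xi q=1+\frac{\tau a\,\partial_\xi F_\e}{1+\tau bF_\e}.
\end{gathered}
\end{equation}
Suppose that $H>H_0$. Fix any $\ell\ge2$, put $\lambda=1-\tau H_\e$, and
define $t_1$ to be the time at which $\lambda=\e^\ell$. Then
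\begin{equation}\label{5.3}
\e\log t_1\to1/H .
\end{equation}
For $t\le t_1$ we have $1+\tau bF_\e\ge c>0$ and
$\partial_\xi q\ge c\lambda$, for every $I$. The chain rule therefore
gives
$$
|\tilde V|\le C,\qquad|D\tilde V|\le C\lambda^{-1},\qquad
|D^\alpha\tilde V|\le C\lambda^{-C},\quad|\alpha|\le M-23 .
$$
Let $z=V-\tilde V$. As long as $\|z\|_{M-25}\le1$, the energy inequality
for the difference of the two equations gives, for $l\le M-25$,
$$
\frac d{ds}\|z\|_l\le C\e\lambda^{-1}\|z\|_l
+C\e\lambda^{-C}\|z\|_{l-1}+Ce^{-s/3}.
$$
Since $\int\e\lambda^{-1}ds\le C\log(1/\lambda)$, induction on $l$ shows
that $\|z\|_{M-25}\le C\lambda^{-C}e^{-s_1/3}$. Using the equations for
the $s$-derivatives, we conclude that
\begin{equation}\label{5.4}
\|D^\alpha(V-\tilde V)\|_{L^2\cap L^\infty}=O(\e^\infty),
\qquad|\alpha|\le M-30,\quad t\le t_1 .
\end{equation}

Lemma \ref{energy} now applies with $\theta_1=C\e/t\lambda$ and
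$\theta_2=C\e/t\lambda^C$ for $s\ge s_1$. The same induction gives
$E_M\le C\lambda^{-C}\le C\e^{-C\ell}$. This is much smaller than
$\e e^{\eta s_1}$, so \eqref{4.4} is improved again. Hence $T_\e>t_1$.

If $H=H_0$, we stop instead at an arbitrary fixed $\tau<1/H$, and the
argument applies with $\lambda=1$. This proves the first assertion of
Theorem \ref{T1}.

\section{Upper bounds for the lifespan}

Assume that $H>H_0$. We shall show that $T_\e\le2t_1$ if $\ell$ is large
and $\e$ is small. In view of \eqref{5.3}, this will complete the proof
of Theorem \ref{T1}. Choose $I$ so that $H_\e$ is attained by the $I$-th
family.

We first put the equations in the form \eqref{2.1}. Summing over
$1\le j,k\le3$, we can write them as
\begin{equation}\label{6.1}
G^{00}\partial_t^2u+2G^{0j}\partial_t\partial_ju
-G^{jk}\partial_j\partial_ku=B(u').
\end{equation}
The matrices depend on $u'$. Those with an index $0$ are symmetric, and
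$(G^{jk})^T=G^{kj}$. For small $u'$, $G^{00}$ and the block matrix
$(G^{jk})$ are positive definite. Together with
$G^{kj}(\partial_tw_j-\partial_jw_0)=0$, \eqref{6.1} is a symmetric
hyperbolic system for $w=u'$.

After a constant change of basis, the coefficient of $\partial_t$ in
this system is the identity at $w=0$. Its spatial symbol
$\mathbf A(\omega)$ at $w=0$ has eigenvalues $\pm c_J$ and $0$. The
eigenvalue $c_I$ is simple, and its unit eigenvector $e(\omega)$
corresponds to a constant multiple of $\hat\omega\otimes e_I$. The
smooth map $e:S^2\to S^{4N-1}$ omits a point, which we may take to be
the first basis vector. Let $O(\omega)$ be the reflection that exchanges
this vector with $e(\omega)$. Set
$$
t'=\e\log(t/t_1),\qquad q=r-c_It,\qquad
w=\frac\e t\,O(\omega)v,\qquad h=\frac\e{t_1}.
$$
Since $t/\e=h^{-1}e^{t'/\e}$, the system for $v(t',q,\omega)$ has the
form \eqref{2.1} on $\Sigma=S^2$, with
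$$
J=e^{t'/\e}\,O^T(\mathbf A(\omega)-c_I)O .
$$
The variable $q$ enters the coefficients only through $t/r$, a function
of $q/t$ which we cut off outside $\mathcal Z_I$. For $0\le t'\le\e$ the
derivative $\partial_vA$ is bounded independently of $\e$, and the other
norms in \eqref{2.3} are $O(\e^{-m-3})$. We take $K=\e^{-m-4}$.

Let $\bar v$ be the maximal solution of this system with data
$\chi(2q/\delta_0t_1)\,v(0,\cdot)$. We claim that, for a constant
$\beta\ne0$,
\begin{equation}\label{6.2}
\bar v-(\beta\tilde V,0)=O(\e^\infty)\quad\text{at }t'=0,
\end{equation}
in $L^2\cap L^\infty$ and with all derivatives in $(t',q,\omega)$ of
order at most $M-30$.

Where $|q|<\delta_0t_1/2$, the derivatives of $\bar v$ and $v$ agree at
$t'=0$, and the claim follows from Lemma \ref{zone} and \eqref{5.4}.
Elsewhere the data and their derivatives with respect to $t_1\partial_q$
and $\Omega$ are $O(t_1^{-1+})$. Since
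$h^{-1}\partial_q=\e^{-1}t_1\partial_q$, the equation shows that the
$t'$-derivatives are $O(\e^{-C}t_1^{-1+})$ there. The same is true of
$V$, and both functions are supported in $|q|\le Ct_1$. Together with
\eqref{5.4}, this proves \eqref{6.2}.

We next check \eqref{2.4} for $(\beta\tilde V,0)$. Take
$\kappa=\theta a_I/\beta$, where $\theta>0$ is fixed so small that
$\vartheta=\theta/\tau(1+\tau bF_\e)\le1/2$ for $\tau$ near $1/H$. Then
$y=q-\theta a\tilde V$, and \eqref{5.2} gives
$$
\partial_\xi y=\vartheta+(1-\vartheta)\partial_\xi q\ge c,\qquad
\mu=\frac{\partial_\xi q}{\partial_\xi y},\qquad
\partial_\tau\partial_\xi q=\frac{\partial_\xi q-1}{\tau(1+\tau bF_\e)}.
$$
Thus $\xi\mapsto y$ is a diffeomorphism, uniformly in $\e$, and the
derivatives of $U$ are bounded in $L^2\cap L^\infty$. Where $\mu$ is
small, so is $\partial_\xi q$, and then
$\partial_\tau\partial_\xi q\le-c$. Passing from fixed $\xi$ to fixed
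$y$ changes $\partial_\tau\mu$ by
$O(|\partial_\xi\mu|)=O(\mu^{1/2})$. As $\partial_{t'}=\partial_\tau$,
we obtain \eqref{2.4} with room to spare. By \eqref{5.1}, the constant
$K_0$ depends only on the equation and on $F$. Also
$\inf\mu\le C\e^\ell$ at $t'=0$.

We now fix the parameters in the following order. The constant $K_0$ and
$k=4$ determine $m$ and $\Lambda$. We take $M=2m+100$ and
$\ell=(m+4)\Lambda+2$, then $\eta$, and finally $\e$ small.

The derivatives of $\tilde V$ in $(t',q,\omega)$ are $O(\e^{-C})$ at
$t'=0$, and $\partial_qy\ge1/2$. Hence, by \eqref{6.2}, replacing
$(\beta\tilde V,0)$ by $\bar v$ changes $U$ and its derivatives of order
at most $m$ by $O(\e^\infty)$. Since $h=O(\e^\infty)$, Corollary
\ref{blow} applies to $\bar v$.

We conclude that $\partial_q\bar v$ becomes unbounded at a time
$T'\le C\e^\ell$, at a point $(y,\omega)$ where initially $\mu\le1/K_0$.
We may assume $K_0\ge2$, and then $|\partial_\xi F_\e|\ge c$ at this
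point. Since $\xi\partial_\xi F_\e$ is bounded, the point lies in
$|q|\le C$.

The speed of propagation in $q$ is at most $C/h$, and
$T'/h\le C\e^{\ell-1}t_1=o(t_1)$. The singular point is therefore
interior to the domain of determinacy of $\{|q|<\delta_0t_1/2\}$. By
local uniqueness, $\bar v=v$ in this domain as long as both are smooth.
So $u$ cannot be smooth up to time $t_1e^{T'/\e}\le2t_1$. This completes
the proof of Theorem \ref{T1}. \qed

\section{The lifespan of elastic waves}

To prove Theorem \ref{T2} we need substitutes for the estimates of \S4.
Let $\mathcal L=c_2^2\Delta+(c_1^2-c_2^2)\nabla\dv$. We replace the
$\Omega_{ij}$ by the generators of simultaneous rotations of $x$ and
$u$, which commute with $\mathcal L$. We keep only the energy terms in
the definition of $E_l$. The equation has the form \eqref{6.1}, with
$$
(G^{jk})_{il}=c_2^2\delta_{jk}\delta_{il}
+(c_1^2-c_2^2)\delta_{ij}\delta_{kl}+O(|\nabla u|).
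$$
The usual energy inequality then gives \eqref{4.3}, where now $\theta_1$
and $\theta_2$ are the $L^\infty$ norms of $\Gamma^\beta u'$ for
$|\beta|\le1$ and $|\beta|\le M/2+1$.

Along with \eqref{4.4} we make the inductive assumption
\begin{equation}\label{7.1}
|\Gamma^\beta u'|\le\e^{1/2}(1+t)^{-1},\qquad
r\le c_2t/4,\quad|\beta|\le M/2+1 .
\end{equation}
We shall use the standard weighted Sobolev inequality (Lemma 3.4 of
\cite{KSS}),
$$
\langle r\rangle|v|\le C\sum_{|\alpha|\le2}\|\Gamma^\alpha v\|_2 .
$$
With \eqref{7.1} it gives $|\Gamma^\beta u'|\le C\e^{1/2}t^{-1+}$
everywhere, for $t\ge1$ and the same $\beta$. Hence
$(\partial_t^2-\mathcal L)\Gamma^\alpha u$ is the spatial divergence of
a function with $L^2$ norm $O(\e t^{-1+})$. The data lie in
$L^2\times\dot H^{-1}$, so Duhamel's formula and the Sobolev inequality
yield
\begin{equation}\label{7.2}
\|\Gamma^\alpha u\|_2+\langle r\rangle|\Gamma^\alpha u|\le C\e t^{0+},
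\qquad|\alpha|\le M-3 .
\end{equation}

In $r\le c_2t/2$ the operator $\mathcal L-t^{-2}r^2\partial_r^2$ is
strongly elliptic. Eliminating $\partial_t$ as in \eqref{4.6}, we find
for $v=\Gamma^\alpha u$ that
$$
|(\mathcal L-t^{-2}r^2\partial_r^2)v|\le
Ct^{-1}\sum_{j\le1}|\nabla L^jv|+Ct^{-2}\sum_{j\le2}|L^jv|
+C\sum_{|\beta|\le|\alpha|}|\Gamma^\beta Q| .
$$
We apply interior elliptic estimates on balls of radius comparable to
$t$, shrinking the ball at each step. The $L^2$ estimate gives
$\|\nabla^2v\|_2\le C\e t^{-1+}$. Hence $\|v\|_6\le C\e t^{0+}$ and
$\|v'\|_6\le C\e t^{-1+}$.

The right side is therefore $O(\e t^{-2+})$ in $L^6$, and so is
$\nabla^2v$. Morrey's inequality and
$\partial_t=t^{-1}(L-r\partial_r)$ now give
\begin{equation}\label{7.3}
|\Gamma^\alpha u'|\le C\e t^{-3/2+},\qquad
r\le c_2t/4,\quad|\alpha|\le M-15 .
\end{equation}
This improves \eqref{7.1}.

For $r\ge c_2t/4$ we let $u^1$ and $u^2$ be the radial and tangential
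parts of $u$, and $\psi^I=ru^I$. In polar coordinates
\begin{multline*}
r\mathcal Lu=c_1^2\partial_r^2\psi^1+c_2^2\partial_r^2\psi^2\\
+\frac{c_1^2-c_2^2}r\,\partial_r
\bigl(\omega\dv_{S^2}\psi^2+\nabla_{S^2}(\omega\cdot\psi^1)\bigr)
+r^{-2}\mathcal D\psi,
\end{multline*}
where $\mathcal D$ is a second order operator on $S^2$. The same formula
holds for $\Gamma^\alpha u$. The last term plays the role of
$r^{-2}\Delta_{S^2}\psi$ in \S4, so the only new linear term in $\Phi$
is the one with the factor $1/r$.

In the proof of Lemma \ref{decay}, its integral from $r$ to $\infty$ is
$O(\e t^{0+}/r)$, by \eqref{7.2} and an integration by parts. So
\eqref{4.5} holds for $r\ge c_2t/4$. In the proof of Lemma \ref{zone},
$qt$ times this term is a combination of $\zeta$ and $\Gamma\zeta$, as
required. In the equation for $\psi^I$ it involves only
$\partial_r\psi^J$ with $J\ne I$, and so it contributes $\cO(t^{-1})$ to
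\eqref{4.8}. The same is true of the cubic and higher order terms in
$Q$.

It remains to identify the quadratic terms in \eqref{4.8}. Let
$\mathcal W_3$ be the cubic Taylor term of $\mathcal W$. Up to a
constant factor, they are $\partial_q$ of the gradient of
$V\mapsto\mathcal W_3(V\otimes\omega)$, with $V$ restricted to be
parallel or orthogonal to $\omega$. For $V\perp\omega$ this cubic
vanishes, because the rotation by $\pi$ about $\omega$ sends $V$ to
$-V$. Thus the shear profile satisfies \eqref{4.8} without quadratic
terms. The profile of $\omega\cdot u$ satisfies \eqref{4.8} with $a_1=a$
and $b_1=0$. Its limit for the linear solution is $F$, since
$r\dv u_0=\partial_r(r\,\omega\cdot u_0)+O(t^{-1+})$ near the cone.

The argument of \S5 now applies with $H_0=0$. Indeed, by \eqref{7.3},
\eqref{4.5} and \eqref{4.7}, the functions $\theta_1$ and $\theta_2$
used there only need to be increased by the integrable function
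$C\e(1+t)^{-5/4}$. If $H=0$, this finishes the proof.

If $H>0$, it is attained by the pressure wave. Since $c_1$ is a simple
eigenvalue of $\mathbf A(\omega)$, with eigenvector corresponding to
$\hat\omega\otimes\omega$, the argument of \S6 applies as well. This
completes the proof of Theorem \ref{T2}. \qed

\end{document}
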